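\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\FN}{F_{N}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\LL}{\mathcal L}
\newcommand{\CA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\inv}{^{-1}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\title{Expansion factors of free group automorphisms\\ and of their inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper deals with two numbers attached to an outer automorphism
$\Phi$ of the free group $\FN$ of rank $N\geq2$: its {\em expansion
factor} $\lambda(\Phi)$, the exponential rate at which words grow
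under iteration of $\Phi$, and the expansion factor
$\lambda(\Phi\inv)$ of its inverse. They agree if $\Phi$ comes from a
surface homeomorphism, but not in general. In \cite{thurston},
W.~Thurston raised the problem of classifying the pairs
$(\lambda(\Phi),\lambda(\Phi\inv))$. We solve this problem, both for
arbitrary and for fully irreducible automorphisms.

\smallskip

A real algebraic integer $\lambda\geq1$ is a {\em Perron number} if
all its other Galois conjugates have modulus less than $\lambda$. It
is a {\em weak Perron number} if they have modulus at most $\lambda$,
or equivalently, if some positive power of $\lambda$ is Perron.

\begin{thm}\label{thm:iwip}
For real numbers $\lambda$ and $\mu$ the following are equivalent:
\begin{enumerate}
\item[(1)] Both $\lambda$ and $\mu$ are Perron numbers greater than $1$.
\item[(2)] For some $N\geq2$ there is a fully irreducible
$\Phi\in\Out(\FN)$ with $\lambda(\Phi)=\lambda$ and
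$\lambda(\Phi\inv)=\mu$.
\item[(3)] For every sufficiently large $N$ there is an atoroidal
fully irreducible $\Phi\in\Out(\FN)$ with $\lambda(\Phi)=\lambda$ and
$\lambda(\Phi\inv)=\mu$.
\end{enumerate}
\end{thm}

For instance, there is a fully irreducible automorphism which expands
by $2$ while its inverse expands by $3$. Without irreducibility, the
answer is the one that Thurston mentioned as a possibility:

\begin{thm}\label{thm:all}
A pair $(\lambda,\mu)$ equals $(\lambda(\Phi),\lambda(\Phi\inv))$ for
some $N$ and some $\Phi\in\Out(\FN)$ if and only if either
$\lambda=\mu=1$, or both are weak Perron numbers greater than $1$.
\end{thm}

In a fixed rank the two factors are no longer independent: the ratio
of their logarithms is bounded. We determine the order of magnitude of
the best bound.

\begin{thm}\label{thm:rank}
Every $\Phi\in\Out(\FN)$ satisfies
$\lambda(\Phi\inv)\leq\lambda(\Phi)^{4N-2}$. The exponent cannot be
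replaced by any number less than $N-1$.
\end{thm}

Our point of view resembles that of T.~Coulbois, A.~Hilion and M.~Lustig
\cite{chl}: a lamination of $\FN$ is tied to no particular basis, but
once coordinates are chosen it is described by a language of finite
words. We choose separate coordinates for the attracting laminations
of $\Phi$ and of $\Phi\inv$, in such a way that both languages are
produced by the same recurrence, read forwards and backwards. Short
words of these languages show that no cancellation occurs and that
$\Phi$ is fully irreducible. What remains are two systems of length
equations, one in $\Q(\lambda)$ and one in $\Q(\mu)$, and we arrange
that they can be solved independently.

\smallskip

The closest earlier work is \cite{thurston} itself (see also
\cite{ddh}). There every weak Perron number is realized by a train
track map with irreducible transition matrix, with no control of the
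inverse. Pairs are treated there for {\em bipositive} automorphisms,
in which case $\lambda$ and $\mu$ are units and the conjugates of
$\lambda$ and $\mu\inv$ lie in the annulus
$\mu\inv\leq|z|\leq\lambda$. We borrow from Thurston the use of long
chains of edges, each mapped to the next, and of the eventual
periodicity of $\lambda^n$ modulo a power of $2$. The geometric use of
the lattice $\Z[\lambda]$ goes back to D.~Lind \cite{lind}.

The existence of some exponent as in Theorem~\ref{thm:rank} is due to
M.~Handel and L.~Mosher \cite{hm}. Y.~Algom-Kfir and M.~Bestvina
\cite{akb} gave a proof by means of a potential function on Outer
space, with an exponent that is exponential in $N$. We follow their
strategy with a different potential. S.~Dowdall, I.~Kapovich and
C.~Leininger \cite{dkl} showed that the exponent must depend on $N$.
The lower bound $N-1$ is elementary, and its analogue for word lengths
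appears in \cite{lsv}.

\smallskip

The construction occupies \S\ref{sec:rec} and \S\ref{sec:tt}, the
arithmetic \S\ref{sec:weights}, and the two are combined in
\S\ref{sec:proof}. The last section can be read on its own.

\section{Expansion factors and laminary languages}\label{sec:prelim}

Fix a basis $\CA$ of $\FN$. We write $|g|$ for the length of
$g\in\FN$ and $\|g\|$ for its cyclically reduced length. For any
automorphism $\phi$ in the class $\Phi$ one has
\begin{equation}\label{eq:growth}
\lambda(\Phi)=\sup_{g\neq1}\,\limsup_{m\to\infty}\|\phi^m(g)\|^{1/m}
=\lim_{m\to\infty}\,\max_{a\in\CA}|\phi^m(a)|^{1/m}.
\end{equation}
This number is the spectral radius of a non-negative integer matrix,
hence a weak Perron number; see \cite{bh,levitt}. The class $\Phi$ is
{\em fully irreducible} if no positive power preserves the conjugacy
class of a non-trivial proper free factor. In this case the matrix can
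be taken primitive, and $\lambda(\Phi)$ is a Perron number greater
than $1$ \cite{bh}. The class is {\em atoroidal} if no positive power
fixes a non-trivial conjugacy class. Both properties pass to
$\Phi\inv$. Thus in Theorem~\ref{thm:iwip} only the implication
$(1)\Rightarrow(3)$ needs proof.

\smallskip

Let $\Phi$ be represented by a homotopy equivalence $f$ of a finite
graph $\Gamma$, which sends vertices to vertices and edges to
non-trivial reduced edge paths. A {\em direction} at a vertex is an
oriented edge starting there, and $Df$ sends a direction to the first
edge of its image. A {\em turn} is a pair of distinct directions at
the same vertex. It is {\em illegal} if some power of $Df$ identifies
them, and {\em legal} otherwise. If the image of every edge crosses
only legal turns, then $f$ is a {\em train track map}.

Suppose that $f$ is a train track map with primitive transition matrix
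and is not a homeomorphism. Then $\lambda(\Phi)>1$ is the spectral
radius of this matrix. In particular, if the edges can be given
positive lengths which $f$ multiplies by $\lambda$, then
$\lambda(\Phi)=\lambda$. We denote by $\LL(f)$ the set of edge paths
contained in some $f^m(e)$, with $e$ an oriented edge. It is closed
under inversion and passing to subpaths, and by primitivity each of
its paths can be extended on both sides. It is thus a laminary
language in the sense of \cite{chl}, written in the edges of $\Gamma$,
and it describes the attracting lamination of $\Phi$. The {\em
Whitehead graph} at a vertex has the directions there as its vertices,
and the turns crossed by paths of $\LL(f)$ as its edges.

A {\em periodic Nielsen path} is a non-trivial reduced path, possibly
with endpoints inside edges, which is homotopic relative to its
endpoints to its image under a positive power of $f$. If there is one,
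then by \cite[Lemma~3.4]{bh} there are non-trivial legal paths
$\alpha,\beta$, whose initial directions form an illegal turn, such
that
\begin{equation}\label{eq:nielsen}
f^m(\alpha)=\tau\alpha,\qquad f^m(\beta)=\tau\beta
\end{equation}
for some $m\geq1$ and some path $\tau$. If there is none, then $\Phi$
is atoroidal, since a periodic conjugacy class is represented by a
concatenation of periodic Nielsen paths. We use the following
criterion of C.~Pfaff \cite[Proposition~4.1]{pfaff}; see also
\cite{kapovich}.

\begin{prop}\label{prop:criterion}
If $\Phi$ is represented by a train track map with primitive
transition matrix, with connected Whitehead graphs at all vertices,
and without periodic Nielsen paths, then $\Phi$ is fully irreducible.
\qed
\end{prop}

The ranks in our construction will be very large, which leads to the
following question.

\begin{quest}\label{quest}
How large must $N$ be, if some $\Phi\in\Out(\FN)$ has
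$\lambda(\Phi)=\lambda$ and $\lambda(\Phi\inv)=\mu$?
\end{quest}

We give a lower bound in \S\ref{sec:folds}.

\section{Reversible recurrences}\label{sec:rec}

Fix integers $j\geq1$, $p>2j$ and $M\geq3$, and for each $i\in\Z/M\Z$
an integer $k_i\geq3p$. Let $N=\sum k_i$, and let $\FN$ have the basis
\[
\CA=\{x_{i,n}\mid i\in\Z/M\Z,\ 0\leq n<k_i\}.
\]
The letter $x_{i,n}$ belongs to the {\em family} $i$, and it has {\em
level} $n$ and {\em depth} $k_i-n$. Letters of level $j$ are called
{\em low}, and letters of depth $j$ are called {\em high}. A {\em
syllable} of a reduced word is a maximal subword which is a power of
one letter.

\begin{defn}
Let $a,b\geq1$. A {\em filler of shape $(a,b)$} is a word
$g_1^{\pm3}g_2^{\pm3}\cdots g_{a+b}^{\pm3}$, where $g_1,\ldots,g_a$
are low letters, $g_{a+1},\ldots,g_{a+b}$ are high letters, and
consecutive letters are distinct.
\end{defn}

For each $i$ choose fillers $U_i,V_i,W_i$ and an integer $n_i$ with
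$p<n_i<k_i-p-1$. With any choice of signs, put
\[
P_i=x_{i+1,\,p}^{\pm2}\,U_i,\qquad
Q_i=V_i\,x_{i+1,\,k_{i+1}-p}^{\pm2},\qquad
B_i=x_{i,n_i}^{\pm1}\,x_{i,n_i+1}^{\pm1},
\]
and define
\begin{equation}\label{eq:rec}
C_i=W_i\,Q_i\,x_{i,0}\,Q_i\inv B_i,\qquad
x_{i,k_i}=P_i\,C_i\,P_i\inv .
\end{equation}
The words $P_i,Q_i,W_i,B_i$ contain no letter of level $0$. Hence the
elements $x_{i,n}$ with $1\leq n\leq k_i$ form a second basis $\CA'$
of $\FN$.

\begin{defn}
The automorphism $\phi$ given by $\phi(x_{i,n})=x_{i,n+1}$ for
$0\leq n<k_i$ is called {\em admissible} with respect to $\CA$.
\end{defn}

Write the elements of $\CA'$ as $x'_{i,n}=x_{i,k_i-n}$, with
$0\leq n<k_i$, and put $x'_{i,k_i}=x_{i,0}$. Then
$\phi\inv(x'_{i,n})=x'_{i,n+1}$. This renaming exchanges level and
depth, so that the inverse of a filler of shape $(a,b)$ becomes a
filler of shape $(b,a)$. Solving (\ref{eq:rec}) for $x_{i,0}$ gives
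\[
x'_{i,k_i}=Q_i\inv\,
\bigl(W_i\inv P_i\inv\,x'_{i,0}\,P_i\,B_i\inv\bigr)\,Q_i ,
\]
which is again of the form (\ref{eq:rec}). We have shown:

\begin{prop}\label{prop:reverse}
If $\phi$ is admissible with respect to $\CA$, then $\phi\inv$ is
admissible with respect to $\CA'$, with fillers $U'_i=V_i\inv$,
$V'_i=U_i\inv$, $W'_i=W_i\inv$ and with $B_i'=B_i\inv$. \qed
\end{prop}

\section{Train tracks}\label{sec:tt}

Let $\phi$ be admissible. We build a graph $\Gamma$ from a base vertex
$o$ by adding, for each letter $x_{i,n}\in\CA$, an edge $u_{i,n}$ from
$o$ to a new vertex $v_{i,n}$, and a loop $y_{i,n}$ at $v_{i,n}$. The
syllable $x_{i,n}^c$ is represented by the path
$u_{i,n}\,y_{i,n}^c\,\bar u_{i,n}$, which we also call a syllable. For
a reduced word $w$ let $[w]$ be the concatenation of its syllables. It
is a reduced loop at $o$. The automorphism $\phi$ is induced by the
map $f:\Gamma\to\Gamma$ with
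\[
\begin{array}{lll}
f(u_{i,n})=u_{i,n+1},\quad & f(y_{i,n})=y_{i,n+1}\quad & (n<k_i-1),\\[2pt]
f(u_{i,k_i-1})=[P_i], & f(y_{i,k_i-1})=[C_i].
\end{array}
\]
We write $(i,n)$ for the direction $u_{i,n}$ at $o$.

\begin{lem}\label{lem:turns}
The map $f$ is a train track map. Its illegal turns are exactly the
turns $\{(i,k_i-s),\,(i+1,p-s)\}$ at $o$, with $1\leq s\leq p$.
\end{lem}

\begin{proof}
We have $Df(i,n)=(i,n+1)$ for $n<k_i-1$, and $Df(i,k_i-1)=(i+1,p)$.
So $Df$ permutes the directions of level at least $p$ in a single
cycle. Each remaining direction $(i+1,p-s)$ is identified by $Df^s$
with $(i,k_i-s)$, which we call its partner. The partners lie on the
cycle and are pairwise distinct. This gives the list of illegal turns
at $o$.

The letters of $P_i$ and $C_i$ all have depth $j$ or depth at least
$p$. Those of level less than $p$ are the low letters and $x_{i,0}$.
The partner of a low letter has depth $p-j$, strictly between $j$ and
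$p$, so it does not occur in these words. The partner of $x_{i,0}$
lies in the family $i-1$, while its neighbours in $C_i$ lie in the
family $i+1\neq i-1$. Also, adjacent syllables in the defining
expressions of $P_i$ and $C_i$ have distinct letters. Hence these
expressions are reduced, and $[P_i]$ and $[C_i]$ cross only legal
turns at $o$.

The three directions at $v_{i,n}$ are sent by $Df^{k_i-n}$ to the
directions of the last letter of $U_i$, the first letter of $W_i$ and
the last letter of $B_i$. The first is high, the second is low and the
third is neither. They are distinct, and by the previous paragraph no
two of them form an illegal turn. So all turns at $v_{i,n}$ are legal.
\end{proof}

The following property of the language will exclude Nielsen paths.

\begin{lem}\label{lem:odd}
If $n<p$ and $u_{i,n}\,y_{i,n}^c\,\bar u_{i,n}\in\LL(f)$, then $c$ is
odd.
\end{lem}

\begin{proof}
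Each $f^m(e)$ is a single edge or a reduced concatenation of
syllables. A syllable of $f^{m+1}(e)$ is either a syllable of some
$P_i^{\pm1}$ or $C_i^{\pm1}$, or it is the image of a syllable of
$f^m(e)$ with the same exponent and with level one less. In $P_i$ and
$C_i$, even exponents occur only at levels $\geq p$. The claim follows
by induction on $m$.
\end{proof}

\begin{prop}\label{prop:iwip}
The outer class of an admissible automorphism is fully irreducible and
atoroidal.
\end{prop}

\begin{proof}
We check the hypotheses of Proposition~\ref{prop:criterion}.

Every edge has an iterate which contains a syllable. A syllable of the
family $i$ has an iterate which contains $[P_i]$ and $[C_i]$, up to
orientation, and hence syllables of $x_{i+1,p}$ and $x_{i,0}$. So the
transition matrix is irreducible. Since $f(y_{i,k_i-1})$ crosses both
$y_{i,n_i}$ and $y_{i,n_i+1}$, the transition graph has cycles of the
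coprime lengths $k_i-n_i$ and $k_i-n_i-1$. Thus the matrix is
primitive.

The language $\LL(f)$ contains $[x_{i,0}]$ and hence every
$[x_{i,n}]$ with $n<k_i$. This makes the Whitehead graph at $v_{i,n}$
connected. The set of edges of the Whitehead graph at $o$ is stable
under $Df$. The word $B_i$ provides an edge $\{d,Df(d)\}$ with $d$ on
the cycle, so the whole cycle lies in one component. The word $C_i$
joins $(i,0)$ to a direction on the cycle, and applying $Df^n$ joins
$(i,n)$ to the cycle for each $n<p$. So this graph is connected too.

Finally, suppose that $\alpha$ and $\beta$ satisfy (\ref{eq:nielsen}).
The same equations, with other paths $\tau$, then hold for all
multiples of $m$. A short terminal segment of $\alpha$ lies in one
edge, and its images under these powers of $f$ eventually contain
$\alpha$. So $\alpha$ is an initial segment of arbitrarily long paths
$\tilde\alpha\in\LL(f)$. The same holds for $\beta$, with paths
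$\tilde\beta$. By Lemmas~\ref{lem:turns} and~\ref{lem:odd} we may
assume that $\tilde\alpha$ starts with $u_{i,k_i-s}$, and that
$\tilde\beta$ starts with $[x_{i+1,p-s}^c]$ for some odd $c$. Then
$f^s(\tilde\alpha)$ starts with $[x_{i+1,p}^{\pm2}]$, while
$f^s(\tilde\beta)$ starts with $[x_{i+1,p}^{c}]$. These two paths
separate at the vertex $v_{i+1,p}$, hence along a legal turn. Their
images under all powers of $f$ therefore separate along legal turns as
well. But by (\ref{eq:nielsen}) the images of $\tilde\alpha$ and
$\tilde\beta$ under any power of $f^m$ separate along the illegal turn
formed by $\alpha$ and $\beta$. This is a contradiction.
\end{proof}

\section{Weights}\label{sec:weights}

Let $\lambda>1$ be a Perron number and let $K=\Q(\lambda)\subset\R$.
The letter $z$ will always denote a Galois conjugate of $\lambda$
other than $\lambda$ itself. For $\xi\in K$ we write $\xi(z)$ for its
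image under the embedding $\lambda\mapsto z$, and $\xi(\lambda)=\xi$.
These embeddings extend to coordinates on $K_\R=K\otimes_\Q\R$,
subject only to $\xi(\lambda)\in\R$ and
$\xi(\bar z)=\overline{\xi(z)}$. The ring $\Lambda=\Z[\lambda]$ and
its non-zero ideals are lattices in $K_\R$. If $\lambda$ is an
integer, all conditions on $z$ below are empty.

\begin{defn}
A {\em weight} is a pair $\omega=(\sigma,\rho)$ of positive elements
of $K$. For $c\neq0$ we put $\omega[c]=2\sigma+|c|\rho$.
\end{defn}

Thus $\omega[c]$ is the length of a syllable $u\,y^c\,\bar u$ if $u$
and $y$ have lengths $\sigma$ and $\rho$. The reason for using
$\Gamma$ instead of a rose is that $\omega[1]$ and $\omega[3]$ are
independent parameters. The first measures the unavoidable letter
$x_{i,0}$ in (\ref{eq:rec}), and we make it highly divisible by
$\lambda$, with very small conjugates. The second measures the
syllables of a filler, and we let it range over a fine lattice.

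\smallskip

As $\Lambda/4\Lambda$ is finite, we can fix $h\geq0$ such that
$\lambda^h\equiv\lambda^{h+q}$ modulo $4\Lambda$ for some $q\geq1$.

\begin{prop}\label{prop:weights}
Let $j\geq1$, $k>2j$ and $b_0\geq1$ be integers, and let
$0<\eta\leq1/100$. There are a finite set $D$ of weights, an element
$\omega_*\in D$ and a $\Lambda$-submodule $I\subset K$ with the
following properties.
\begin{enumerate}
\item[(a)] Every $\omega=(\sigma,\rho)\in D$ satisfies
$\frac1{10}\leq\sigma,\rho\leq1$ and $\omega[3]\leq\frac52$. For all
$z$,
\[
|\sigma(z)|,\ |\rho(z)|,\ |\omega[2](z)|\leq1,\qquad
|\omega[1](z)|,\ |\omega_*[3](z)|\leq\eta .
\]
\item[(b)] For every $\omega=(\sigma,\rho)\in D$ one has
$\omega[3]\in I$, and the elements $\omega[1]$, $\lambda^{h+j}\sigma$
and $\lambda^{h+j}\rho$ lie in $\lambda^jI$.
\item[(c)] Let $1\leq a,b\leq b_0$ be integers and put
$m(t)=at^j+bt^{k-j}$. If $T\in\lambda^jI$ satisfies
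\begin{equation}\label{eq:target}
|T-2m(\lambda)|\leq\tfrac14m(\lambda)
\quad\text{and}\quad
|T(z)|\leq\tfrac12m(|z|)\ \text{ for all }z,
\end{equation}
then there are $\omega^1,\ldots,\omega^{a+b}\in D$ with
\[
T=\lambda^j\sum_{r=1}^a\omega^r[3]
+\lambda^{k-j}\sum_{r=a+1}^{a+b}\omega^r[3].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be a large integer. The constants in $O(1/R)$ depend only on
$\lambda,h,j,k,b_0$. By the choice of $h$ we have
$\lambda^h\Lambda+4\Lambda=\lambda^{h+j}\Lambda+4\Lambda$. Let $I$ be
this ideal multiplied by $1/R$, and let
\[
\Omega=\{\xi\in K_\R\mid |\xi(\lambda)-2|\leq\tfrac12,\
|\xi(z)|\leq1\text{ for all }z\}.
\]
Since $3\equiv-1$ modulo $4$, each $w$ in the finite set
$I\cap\Omega$ can be written as
\[
w=3\zeta-4\sigma,\qquad
\zeta\in R\inv\lambda^{h+j}\Lambda,\quad\sigma\in R\inv\Lambda .
\]
We may add $(4t,3t)$ to $(\zeta,\sigma)$ for any
$t\in R\inv\lambda^{h+j}\Lambda$. So we can arrange that
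$\zeta(\lambda)=1+O(1/R)$ and $\zeta(z)=O(1/R)$ for all $z$. Put
$\rho=\zeta-2\sigma$ and $\omega=(\sigma,\rho)$. Then
\[
\omega[1]=\zeta,\quad\omega[3]=w,\quad
\omega[2]=\frac{\zeta+w}2,\quad
\sigma=\frac{3\zeta-w}4,\quad\rho=\frac{w-\zeta}2 .
\]
Let $D$ contain one such pair for each $w\in I\cap\Omega$. Let
$\omega_*$ correspond to some $w$ with $w(\lambda)=2+O(1/R)$ and
$w(z)=O(1/R)$ for all $z$. For large $R$ the above formulas give (a).
Statement (b) follows from $R\inv\lambda^h\Lambda\subset I$.

For (c), define $\xi_n\in K_\R$, for $n=j$ and $n=k-j$, by
\[
\xi_n(\lambda)=\frac{T}{m(\lambda)},\qquad
\xi_n(z)=\frac{|z|^n}{z^n}\cdot\frac{T(z)}{m(|z|)} .
\]
Then $T=a\lambda^j\xi_j+b\lambda^{k-j}\xi_{k-j}$ in the algebra
$K_\R$. By (\ref{eq:target}) we have
$|\xi_n(\lambda)-2|\leq\frac14$ and $|\xi_n(z)|\leq\frac12$. Choose
$w_2,\ldots,w_a\in I$ within $O(1/R)$ of $\xi_j$, and
$w_{a+1},\ldots,w_{a+b}\in I$ within $O(1/R)$ of $\xi_{k-j}$. The
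element
\[
w_1=\lambda^{-j}T-\sum_{r=2}^aw_r-\lambda^{k-2j}\sum_{r=a+1}^{a+b}w_r
\]
lies in $I$ and is within $O(1/R)$ of $\xi_j$. For large $R$,
independent of $a$, $b$ and $T$, all $w_r$ thus lie in $I\cap\Omega$.
The corresponding weights are as required.
\end{proof}

\section{Prescribed expansion factors}\label{sec:proof}

Let $\phi$ be admissible, and assign a weight
$\omega_i=(\sigma_i,\rho_i)$ to each family. Give $u_{i,n}$ the length
$\lambda^n\sigma_i$ and $y_{i,n}$ the length $\lambda^n\rho_i$. Let
$\ell(w)\in K$ be the length of $[w]$, so that a syllable $x_{i,n}^c$
contributes $\lambda^n\omega_i[c]$. The map $f$ multiplies all edge
lengths by $\lambda$ exactly if $\ell(P_i)=\lambda^{k_i}\sigma_i$ and
$\ell(C_i)=\lambda^{k_i}\rho_i$ for all $i$. Spelled out, this reads
\begin{align}
\ell(U_i)&=\lambda^{k_i}\sigma_i-\lambda^p\omega_{i+1}[2],
\label{eq:U}\\
\ell(W_i)&=\lambda^{k_i}\rho_i-2\lambda^{k_{i+1}-p}\omega_{i+1}[2]
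-2\ell(V_i)-(1+\lambda^{n_i}+\lambda^{n_i+1})\,\omega_i[1].
\label{eq:W}
\end{align}
If these equations hold, the outer class of $\phi$ has expansion
factor $\lambda$.

\begin{prop}\label{prop:realize}
Let $\lambda,\mu>1$ be Perron numbers. For every sufficiently large
$N$ there is an admissible automorphism of $\FN$ whose outer class
$\Phi$ satisfies $\lambda(\Phi)=\lambda$ and $\lambda(\Phi\inv)=\mu$.
\end{prop}

\begin{proof}
{\em The constants.} We choose $j$, $p$ and $\eta$ in this order.
Every condition stated for $\lambda$ is imposed for $\mu$ as well.
Since $\lambda$ is Perron, we can choose $j$ with
\begin{equation}\label{eq:j}
\lambda^j\geq640\quad\text{and}\quad
\lambda^j\geq240\,|z|^{j+1}\ \text{ for all }z.
\end{equation}
Put $b_0=\lceil\max(\lambda,\mu)^{j+1}\rceil$. Take
$p>\max(2j,h+j)$ large, put $k=3p$, and take $\eta$ small. The
required sizes of $p$ and $\eta$ are specified in the estimates below.
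Let $D,\omega_*,I$ be given by Proposition~\ref{prop:weights} for
$\lambda$, and $D',\omega'_*,I'$ for $\mu$.

\smallskip

{\em The families.} Write $N=kM+r$ with $0\leq r<k$. Put $k_i=k+1$ for
$r$ of the $M$ families, and $k_i=k$ for the others, which we call
standard. Put $n_i=p+1$ and take all signs positive. If $N$ is large
enough, we can assign to each family a pair
$(\omega_i,\omega'_i)\in D\times D'$, in such a way that every element
of $D\times D'$ is assigned to at least two standard families. Write
$\omega_i=(\sigma_i,\rho_i)$ and $\omega'_i=(\sigma'_i,\rho'_i)$. The
first weights define lengths on the graph of $\phi$. The second
weights, with $\mu$ in place of $\lambda$, define lengths on the graph
of $\phi\inv$ given by Proposition~\ref{prop:reverse}.

\smallskip

{\em The shapes.} Put
$a_i(t)=\lceil\frac12t\mu^{j+k_i-k}\rceil$ and
$b_i(t)=\lceil\frac12t\lambda^{j+k_i-k}\rceil$. We prescribe the
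shapes
\[
U_i:\ (1,\,b_i(\sigma_i)),\qquad
W_i:\ (a_i(\rho'_i),\,b_i(\rho_i)),\qquad
V_i:\ (a_i(\sigma'_i),\,1).
\]
All entries are at most $b_0$. The fillers will use only standard
families, so their letters have level $j$ or $k-j$.

At each syllable of a filler we may now prescribe a first weight in
$D$ and a second weight in $D'$ {\em independently}. Indeed, at least
two standard families carry any given pair, so we can choose the
letters one after the other with consecutive letters distinct.
Equations (\ref{eq:U}) and (\ref{eq:W}) involve only the first
weights, and their analogues for $\phi\inv$ only the second weights.
By Proposition~\ref{prop:reverse}, passing to $\phi\inv$ preserves the
form of the above shapes and exchanges the roles of $\lambda$ and
$\mu$. It therefore suffices to choose the first weights so that
(\ref{eq:U}) and (\ref{eq:W}) hold.

\smallskip

{\em The equations.} Give every syllable of $V_i$ the first weight
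$\omega_*$, so that
\[
\ell(V_i)=\bigl(a_i(\sigma'_i)\lambda^j+\lambda^{k-j}\bigr)\,\omega_*[3].
\]
This determines the right hand sides of (\ref{eq:U}) and (\ref{eq:W}).
Let $T$ be one of them, let $(a,b)$ be the shape of the filler on the
left, and let $t=\sigma_i$ or $t=\rho_i$ accordingly. Then
$b=b_i(t)\geq\lambda^j/20\geq32$. It remains to check the hypotheses
of Proposition~\ref{prop:weights}(c). Since $p\geq h+j$, part (b) of
that proposition shows that every term of $T$ lies in $\lambda^jI$.

For the first inequality in (\ref{eq:target}), part (a) gives
\[
T=t\lambda^{k_i}-\theta\lambda^{k-j}+O(\lambda^{2p}),\qquad
m(\lambda)=b\lambda^{k-j}+O(1),
\]
where $\theta=0$ or $\theta=2\omega_*[3]\leq5$. The implied constants
depend only on $\lambda$, $\mu$ and $j$. We have
$0\leq2b-t\lambda^{j+k_i-k}<2$ and $k=3p$. Hence, for $p$ large in
terms of $\lambda$, $\mu$ and $j$,
\[
|T-2m(\lambda)|\leq8\lambda^{k-j}\leq\tfrac14m(\lambda).
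\]

For the second inequality, part (a) gives
\[
|T(z)|\leq3\max(|z|^p,|z|^{k+1})+O(\eta),
\]
where the implied constant depends only on $\lambda$, $b_0$ and $k$.
If $|z|\geq1$, then (\ref{eq:j}) gives
$m(|z|)\geq b|z|^{k-j}\geq12|z|^{k+1}$. If $|z|<1$, then
$m(|z|)\geq|z|^j\geq12|z|^p$ for $p$ large in terms of $\lambda$ and
$j$. In both cases the first term is at most $\frac14m(|z|)$. Once $p$
is fixed, we take $\eta$ so small that the second term is at most
$\frac14|z|^j\leq\frac14m(|z|)$ for all $z$.

So Proposition~\ref{prop:weights}(c) provides first weights for the
syllables of the filler which give it the length $T$.
\end{proof}

Theorem~\ref{thm:iwip} follows from Propositions~\ref{prop:iwip}
and~\ref{prop:realize}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Expansion factors are weak Perron numbers. It is well known, and
follows also from Theorem~\ref{thm:rank}, that $\lambda(\Phi)=1$ if
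and only if $\lambda(\Phi\inv)=1$. The identity realizes $(1,1)$.

Let $\lambda,\mu>1$ be weak Perron numbers, and choose $q\geq1$ such
that $\lambda^q$ and $\mu^q$ are both Perron. By
Theorem~\ref{thm:iwip}, some automorphism $\phi$ of a free group $F$
realizes $(\lambda^q,\mu^q)$. On the free product of $q$ copies of
$F$, let $\psi$ map each copy identically to the next, and the last
copy to the first by $\phi$. Then $\psi^q$ acts as $\phi$ on every
copy, and (\ref{eq:growth}) shows that $\psi$ realizes
$(\lambda,\mu)$.
\end{proof}

\section{Folds and the rank}\label{sec:folds}

Let $G$ be a finite connected metric graph of rank $N$ in which every
non-trivial reduced closed path has length at least $1$. A {\em core
subgraph} of $G$ is a subgraph, possibly empty or disconnected, whose
vertices all have valence at least $2$ in it. For such a subgraph $H$
we denote by $\vol(H)$ its total length, and we put
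\[
\kappa(H)=b_1(H)-\chi(H)\in\{0,\ldots,2N-1\},
\]
where $b_1$ is the first Betti number and $\chi$ the Euler
characteristic.

\begin{lem}\label{lem:core}
Let $H$ be a core subgraph, and let $\delta$ be a cyclically reduced
loop of length $L$ which crosses some turn at least twice. If $\delta$
is not contained in $H$, then $H^+=H\cup\delta$ satisfies
\[
0<\vol(H^+)-\vol(H)\leq\tfrac L2\,\bigl(\kappa(H^+)-\kappa(H)\bigr).
\]
\end{lem}

\begin{proof}
Counting valences gives $-\chi(H^+)\geq-\chi(H)$, with equality only
if the image of $\delta$ is a circle disjoint from $H$. Also
$b_1(H^+)\geq b_1(H)$, with equality only if every new edge separates
its component of $H^+$. The two equalities cannot both hold. If one
of them holds, then $\delta$ crosses every new edge at least twice, so
the volume increases by at most $L/2$, while $\kappa$ increases by at
least $1$. If neither holds, then $\kappa$ increases by at least $2$
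and the volume by at most $L$.
\end{proof}

\begin{defn}
For $t\geq1$ let $E_G(t)$ be the maximum of $\kappa(H)-\vol(H)/t$ over
all core subgraphs $H$. The {\em potential} of $G$ is
\[
\Psi(G)=\int_1^\infty\bigl(2N-1-E_G(t)\bigr)\,\frac{dt}t .
\]
\end{defn}

Testing with the empty graph and with the core of $G$, we find that
$2N-1-E_G(t)$ lies between $0$ and $\min(2N-1,\vol(G)/t)$. Splitting
the integral at $t=\vol(G)$ gives
\begin{equation}\label{eq:potential}
0\leq\Psi(G)\leq(2N-1)\log\vol(G)+1 .
\end{equation}

Assume now that all edges of $G$ have length $\epsilon\leq1/5$. Let
$G'$ be obtained by folding two edges $e_1,e_2$ with common initial
vertex $v$, and assume that non-trivial reduced closed paths in $G'$
also have length at least $1$.

\begin{lem}\label{lem:fold}
If a non-trivial conjugacy class has length $\ell$ in $G$ and $\ell'$
in $G'$, then
\[
\log\frac{\ell}{\ell'}\leq\frac2{1-2\epsilon}\,
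\bigl(\Psi(G)-\Psi(G')\bigr).
\]
\end{lem}

\begin{proof}
Let $H\subset G$ be a core subgraph and $H'$ the core of its image. If
$H$ contains both $e_1$ and $e_2$, then $H'$ is homotopy equivalent to
$H$, and $\vol(H')\leq\vol(H)-\epsilon$. Otherwise $H'$ is a copy of
$H$, possibly with two vertices identified. In all cases
$\kappa(H')\geq\kappa(H)$ and $\vol(H')\leq\vol(H)$, so that
$E_{G'}\geq E_G$.

Let the cyclically reduced loop $\gamma$ represent the given class in
$G$, and let it cross the turn $\{e_1,e_2\}$ exactly $m$ times.
Successive visits of $\gamma$ to $v$ are at distance at least
$1>4\epsilon$. So $m\leq\ell$, and each crossing causes the
cancellation of exactly two edges: $\ell'=\ell-2m\epsilon$. We may
assume $m\geq1$.

Cut $\gamma$ at these crossings into $m$ closed paths at $v$. Each
uses $e_1$ at both ends, or $e_2$ at both ends, or one of each, and
the first two kinds are equally numerous. Concatenate the paths of the
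first kind in pairs with those of the second kind, and each path of
the third kind with itself. This gives cyclically reduced loops which
cross the turn twice. One of them, say $\delta$, has length at most
$2\ell/m$.

For $t>\ell/m$, Lemma~\ref{lem:core} shows that a subgraph realizing
$E_G(t)$ must contain $\delta$, and hence $e_1$ and $e_2$. For such
$t$ we get $E_{G'}(t)\geq E_G(t)+\epsilon/t$. Therefore
\[
\Psi(G)-\Psi(G')\geq\int_{\ell/m}^\infty\frac{\epsilon\,dt}{t^2}
=\frac{\epsilon m}\ell .
\]
On the other hand, $m\leq\ell$ gives
\[
\log\frac\ell{\ell'}=-\log\Bigl(1-\frac{2\epsilon m}\ell\Bigr)
\leq\frac2{1-2\epsilon}\cdot\frac{\epsilon m}\ell .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:inverse}
Let $\phi$ be an automorphism of $\FN$ with $|\phi(a)|\leq n$ for all
$a\in\CA$. Then every $g\in\FN$ satisfies
\[
\|\phi\inv(g)\|\leq8\,(Nn)^{4N-2}\,\|g\|.
\]
\end{prop}

\begin{proof}
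Let $G_0$ be the rose with petals of lengths $|\phi(a)|$, mapped by
$\phi$ to the rose with petals of length $1$. Subdivide both into
edges of length $\epsilon=1/q$, with $q\geq5$. By \cite{stallings} the
map is a composition of folds $G_0\to\cdots\to G_r$, each a homotopy
equivalence, where $G_r$ is the second rose. As folds do not increase
lengths, non-trivial reduced closed paths have length at least $1$ in
all these graphs.

For $g\neq1$, the class of $\phi\inv(g)$ has length at least
$\|\phi\inv(g)\|$ in $G_0$, and its image has length $\|g\|$ in $G_r$.
We sum the inequalities of Lemma~\ref{lem:fold}, apply
(\ref{eq:potential}) with $\vol(G_0)\leq Nn$, and let $q\to\infty$.
This yields
$\log(\|\phi\inv(g)\|/\|g\|)\leq(4N-2)\log(Nn)+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The inequality follows from Proposition~\ref{prop:inverse}, applied to
the powers of $\phi$, together with (\ref{eq:growth}).

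For the second claim let $n\geq3$, and define $\phi$ on a basis
$x_0,\ldots,x_{N-1}$ by $\phi(x_s)=x_{s+1}$ for $s<N-1$ and
$\phi(x_{N-1})=x_0x_1^n$. This automorphism is positive, and its
abelianization has characteristic polynomial $t^N-nt-1$. So
$\lambda(\Phi)$ is the positive root, and
$\lambda(\Phi)^{N-1}\leq n+1$. The polynomial changes sign on
$[-2/n,0]$. Hence the abelianization of $\phi\inv$ has an eigenvalue
of modulus at least $n/2$, and $\lambda(\Phi\inv)\geq n/2$. The claim
follows by letting $n\to\infty$.
\end{proof}

This gives a partial answer to Question~\ref{quest}: for
$1<\lambda\leq\mu$, the pair $(\lambda,\mu)$ can only occur in ranks
$N\geq\frac12+\frac{\log\mu}{4\log\lambda}$. We do not know the least
rank for a given pair, nor the best exponent between $N-1$ and $4N-2$.

\end{document}
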